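# Chern–Simons modular categories for all compact Lie groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dijkgraaf and Witten predicted a three-dimensional TQFT for each compact Lie group $G$ and level $k\in H^4(BG,\mathbb Z)$. Sawin constructed these theories for connected simple groups, and later work covers all connected groups. We construct a unitary modular category for every compact Lie group, connected or not, at every positive level. We also prove a converse: the construction works exactly at the levels that exist in $H^4(BG,\mathbb Z)$.

## 1. Introduction

Let $G$ be a compact Lie group with identity component $G_0$, and put $\Gamma=G/G_0$. A *level* is a class $k\in H^4(BG,\mathbb Z)$. Its restriction to a maximal torus is an integral quadratic form $x\mapsto\kappa(x,x)/2$ on the cocharacter lattice. The level is *positive* if $\kappa$ is positive definite. For finite $G$ this condition is empty.

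### Previous results

- For finite $G$ the theory is due to Dijkgraaf–Witten [DW] and Freed–Quinn [FQ]. Its modular category is the centre $Z(\mathrm{Vec}_G^k)$, which Evans and Gannon [EG] realized by a conformal net.
- Sawin [Sa] constructed the theories for connected simple groups outside type $D_{2n}$. He showed that the Dijkgraaf–Witten levels are exactly those at which $\pi_1G$ gives even degenerate objects. Schopieray [Sc] refined his prime decomposition.
- Henriques [He] constructed the chiral algebras of all compact connected groups at positive level, as simple current extensions. Their representation categories give the connected case. See [Gal] for recent work on tori.
- For disconnected $G$, Moore and Seiberg [MS] proposed that the theory is an orbifold. In current language it should be a gauging of $\Gamma$ (see [BCPT]). Orbifold theory [Xu, Mü] supplies examples, notably for semidirect products.

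In general, gauging has cohomological obstructions in degrees three and four, and it involves choices [ENO]. To treat an arbitrary pair $(G,k)$, one must use the level both to remove the obstructions and to make the choices. I know of no earlier construction that does this.

### New results

Let $K\to G_0$ be the finite cover by the product of a simply connected semisimple group and the central torus of $G_0$. Let $\mathcal A_{K,\kappa}$ be its loop group net (§4). To *condense* a connected étale algebra means to pass to its category of local modules.

**Theorem A.** *For every compact Lie group $G$ and every positive level $k$, the construction of §5 gives a unitary modular category $\mathrm{CS}(G,k)$, and hence a Reshetikhin–Turaev TQFT. Up to ribbon equivalence, it depends only on the isomorphism class of $(G,k)$. It has the following properties.*

1. *If $G$ is connected, it is obtained from $\operatorname{Rep}\mathcal A_{K,\kappa}$ by condensing the simple currents $\ker(K\to G)$. This recovers Sawin's categories.*
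2. *If $G$ is finite, it is $Z(\mathrm{Vec}_G^k)$.*
3. *If $F$ is a finite group of standard automorphisms (§4) of $\mathcal A_{K,\kappa}$, then $K\rtimes F$ has a level extending $\kappa$ whose category is $\operatorname{Rep}(\mathcal A_{K,\kappa}^F)$.*
4. *$\mathrm{CS}(G_1\times G_2,k_1+k_2)\simeq\mathrm{CS}(G_1,k_1)\boxtimes\mathrm{CS}(G_2,k_2)$.*
5. *It contains $\operatorname{Rep}\Gamma$. For every open subgroup $H$, condensing $\operatorname{Fun}(G/H)$ gives $\mathrm{CS}(H,k|_H)$. In particular it is a $\Gamma$-gauging of $\mathrm{CS}(G_0,k|_{G_0})$.*
6. *It is the representation category of a completely rational conformal net.*
7. *If $p:G'\to G$ is surjective with finite kernel, it is obtained from $\mathrm{CS}(G',p^*k)$ by condensing an algebra of dimension $|\ker p|$.*

Part 7 extends Sawin's quotient construction to finite normal subgroups, which need not be central or abelian. Parts 2, 4 and 5, applied to the open subgroup $G\subset G\times\Gamma$, show that adding a class from $H^4(B\Gamma,\mathbb Z)$ has the effect of the expected Dijkgraaf–Witten twist.

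The construction writes $G=(K\rtimes F)/M$ with $F$ and $M$ finite. When $F$ acts compatibly on the net, the elements of $M$ label invertible twisted sectors. The next theorem extends Sawin's characterization of the levels. Its terms are defined in §§2–4.

**Theorem B.** *A $G$-invariant positive level $\kappa$ on $K$ comes from $H^4(BG,\mathbb Z)$ if and only if, for some presentation of $G$ and some compatible action, these twisted sectors form an $M$-algebra. Condensing any such algebra gives $\mathrm{CS}(G,k)$ for a level $k$ with form $\kappa$.*

**Theorem C.** *Let $K$ be the product of a torus and a compact simply connected group. Let $\kappa$ be a positive level with no factor $E_8$ at level 2. Let $\Gamma$ be a finite group acting on $(K,\kappa)$ by automorphisms preserving a pinning. Let $\mathcal E$ be any $\Gamma$-crossed braided extension of $\operatorname{Rep}\mathcal A_{K,\kappa}$ that induces the corresponding classes of autoequivalences. Then $\mathcal E^\Gamma\simeq\mathrm{CS}(G,k)$ for some extension $G$ of $\Gamma$ by $K$ and some level $k$ extending $\kappa$.*

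As in [Sa], the theories are constructed as modular categories. I do not compare them with a path integral or with twisted $K$-theory, and I do not treat indefinite levels.

The main step converts a level into an explicit central extension of a discrete group, which becomes the multiplication table of a commutative algebra. For a torus this description is Ganter's [Gan]. The subgroup $Q$ below is the quasi-torus used in [FHT]. The automorphisms $\tau_a$ go back to [BMT]. Killing cohomology classes by inflation is a standard device; compare [EG].

We write $\mathbb T=U(1)$ and $e(t)=e^{2\pi it}$.

## 2. Levels as central extensions

### Presentations

Fix a pinning of $G_0$: a maximal torus $T=\mathfrak t/\Pi$, a set of simple roots $\alpha$, and root homomorphisms $\varphi_\alpha:SU(2)\to G_0$ extending the coroots $\alpha^\vee$. Let $\Lambda_r\subset\Lambda_w$ be the coroot and coweight lattices. Let $\mathfrak z$ be the Lie algebra of the centre of $G_0$, and let $S$ be the universal cover of $[G_0,G_0]$. Put
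$$L=\Pi\cap\mathfrak z,\qquad \Lambda=\Lambda_r\oplus L,\qquad K=S\times\mathfrak z/L.$$

Let $Q\subset G$ be the stabilizer of $T$ and of the set of simple roots. Let $P\subset Q$ be the subgroup that permutes the $\varphi_\alpha$. Since $G_0$ is transitive on pinnings, both groups meet every component of $G$. We have $Q\cap G_0=T$ and $P\cap G_0=Z(G_0)$.

A *presentation* of $G$ is a homomorphism $\iota:F\to P$, with $F$ finite, such that $F\to\Gamma$ is onto. It need not be injective.

**Lemma 2.1.**

(a) *Let $P$ be a compact Lie group with an abelian open normal subgroup $Z$. Then $P$ has finite subgroups mapping onto $P/Z$. Any two of them generate a finite group after one is conjugated.*

(b) *Let $F$ be finite, and let $A$ be a finite $F$-module, $\mathbb T$ or $\mathbb C^\times$. Any class in $H^j(F,A)$ with $j\ge2$ is killed by pullback along some surjection of finite groups $F'\to F$.*

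*Proof.* (a) The group $V=Z/Z_{\rm tors}$ is a rational vector space, so $H^1(P/Z,V)=H^2(P/Z,V)=0$. Thus $V$ has a complement in $P/Z_{\rm tors}$, unique up to conjugacy. The preimage of a complement in $P$ is locally finite. A finite subgroup mapping onto $P/Z$ projects onto a complement. Both claims follow.

(b) A class with coefficients $\mathbb T$ or $\mathbb C^\times$ comes from the $|F|$-th roots of unity, so assume $A$ is finite. Map a free profinite group onto $F$. Its cohomology vanishes in degrees $\ge2$ and is the direct limit of the cohomology of its finite quotients. ∎

Hence every level $k$ admits a presentation with $\iota^*k=0$.

Given a presentation, put $\tilde Q=\mathfrak t\rtimes F$. The map $(x,f)\mapsto\exp(-x)\iota(f)$ is a surjection $\tilde Q\to Q$ with discrete kernel
$$N=\{n=(x_n,f_n):\ \exp x_n=\iota(f_n)\}.$$
The inclusions $\Lambda\subset\Pi\subset N$ have finite index. Since $\iota(f_n)\in Z(G_0)$, the element $f_n$ acts trivially on $G_0$, and $x_n\in\Lambda_w\oplus\mathfrak z$. So $n\mapsto x_n$ is a homomorphism. Put $M=N/\Lambda$. The map $n\mapsto f_n$ makes $M\to F$ a crossed module.

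Write $F_\alpha$ for the stabilizer of the simple root $\alpha$. Its image in $G$ commutes with $\varphi_\alpha(SU(2))$.

**Definition.** Let $\kappa$ be a symmetric form on $\mathfrak t$, invariant under $F$ and the Weyl group. A *$\kappa$-extension* is a central extension $\mathbb T\to\hat N\to N$ with an action of $F$, trivial on $\mathbb T$ and lifting conjugation on $N$, such that
$$\hat m\,\hat n=e\big(\kappa(x_m,x_n)/2\big)\,f_m(\hat n)\,\hat m \tag{2.1}$$
for all lifts $\hat m,\hat n$ of $m,n\in N$. It is *admissible* if each $F_\alpha$ acts trivially on the fibre over $\alpha^\vee$.

**Proposition 2.2.** *An admissible $\kappa$-extension determines a level $k$ with form $\kappa$ and $\iota^*k=0$, compatibly with pullback. Every level with $\iota^*k=0$ arises in this way. Two admissible extensions with the same level become isomorphic after pullback along some surjection of finite groups $F'\to F$.*

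We first compare $G$ with $Q$. For $c\in H^4(BQ,\mathbb Z)$, let
$$c_\alpha\in H^2(BU(1),\mathbb Z)\otimes H^2(BF_\alpha,\mathbb Z)=\operatorname{Hom}(F_\alpha,\mathbb T)$$
be the mixed Künneth component of its pullback along $\alpha^\vee\cdot\iota:U(1)\times F_\alpha\to Q$.

**Lemma 2.3.** *Restriction $H^4(BG,\mathbb Z)\to H^4(BQ,\mathbb Z)$ is injective. Its image consists of the classes $c$ with Weyl-invariant form and all $c_\alpha=0$.*

*Proof.* Use the Serre spectral sequence of $G_0/T\to BQ\to BG$. The cohomology of the fibre is torsion-free and lies in even degrees. Its $H_2$ has a basis of Schubert spheres, indexed by the simple roots and permuted by $\Gamma$. Shapiro's lemma gives
$$E_2^{p,2}=\bigoplus_\alpha H^p(BG_\alpha,\mathbb Z).$$
Here $\alpha$ runs over orbit representatives, and $G_\alpha$ is the union of the components fixing the node $\alpha$. Thus $E_2^{1,2}=0$. No nonzero differential reaches $E^{4,0}$, which proves injectivity.

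A class from $G$ has Weyl-invariant form. It has $c_\alpha=0$ because its pullback factors through $SU(2)\times F_\alpha$.

Conversely, suppose $c$ satisfies both conditions. Rationally, $H^4(BG)$ is the space of invariant forms, so a nonzero multiple of $c$ comes from $G$. Therefore $c$ vanishes on the fibre, and its image in
$$E_\infty^{2,2}\subset E_2^{2,2}=\bigoplus_\alpha\operatorname{Hom}(G_\alpha,\mathbb T)$$
is torsion. The components of this image are thus characters of the groups $\pi_0G_\alpha$.

Compare with the fibration
$$S^2\to B(U(1)\times F_\alpha)\to B(SU(2)\times F_\alpha).$$
By naturality, the character at $\alpha$ pulls back to $c_\alpha^{\pm1}$. Since $F_\alpha\to\pi_0G_\alpha$ is onto, all these characters are trivial. So $c$ comes from the base. ∎

*Proof of Proposition 2.2.* We use group cohomology with Borel cochains, and two known results.

First, for a Lie group this cohomology equals that of the classifying space with $\mathbb Z$ coefficients, and equals continuous cohomology with $\mathbb R$ coefficients [Wi]. Hence $H^3(Q,\mathbb T)\cong H^4(BQ,\mathbb Z)$. Also, for $j\ge1$,
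$$H^j(\tilde Q,\mathbb T)=H^j(F,\mathbb T)\oplus(\wedge^j\mathfrak t^*)^F, \tag{2.2}$$
and the summands are detected by restriction to $F$ and to $\mathfrak t$.

Second, let $X(\tilde Q,N)$ be the group of classes of continuously $\tilde Q$-equivariant central extensions $\mathbb T\to\hat N\to N$ in which each $m\in N$ acts as conjugation by $\hat m$. The Huebschmann–Jones–Ratcliffe sequence
$$H^2(\tilde Q,\mathbb T)\to X(\tilde Q,N)\xrightarrow{\ \delta\ }H^3(Q,\mathbb T)\to H^3(\tilde Q,\mathbb T) \tag{2.3}$$
is exact and natural in the pair $(\tilde Q,N)$. See [KT, §2] for locally compact groups. The first map restricts a central extension to $N$.

*Step 1: the form.* In an element of $X(\tilde Q,N)$, a vector $y\in\mathfrak t$ acts by
$$\hat n\mapsto e(b(y,x_n))\,\hat n$$
for a unique $F$-invariant bilinear form $b$. This is clear on the lattice $\Pi$, and extends to $N$ because $\Pi$ has finite index.

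For the pair $(\mathbb R,\mathbb Z)$, the group $X$ is infinite cyclic, generated by $b(x,y)=xy$. In this case $\delta$ is an isomorphism by (2.2) and (2.3). Fix the overall sign of $H^3(-,\mathbb T)\cong H^4(B-,\mathbb Z)$ so that this generator gives the quadratic form $x^2$. Restricting to circles shows that in general $\delta(\hat N)$ has quadratic form $b(x,x)$.

The $\kappa$-extensions are exactly the elements of $X(\tilde Q,N)$ with $b=\kappa/2$. Indeed, (2.1) then says that $m$ acts as conjugation by $\hat m$.

*Step 2: admissibility.* Pull back to the pair $(\mathbb R\times F_\alpha,\mathbb Z)$ along $\alpha^\vee$. Here $X=\mathbb Z\oplus\operatorname{Hom}(F_\alpha,\mathbb T)$, where the second summand records the action on the fibre over $\alpha^\vee$. The map $\delta$ is injective, since $H^2(F_\alpha,\mathbb T)$ maps to zero in $X$. It sends the first summand onto $H^4(BU(1),\mathbb Z)$, and every class in its image vanishes on $F_\alpha$.

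So $\delta(\hat N)_\alpha=0$ exactly when $F_\alpha$ acts trivially on that fibre. By Lemma 2.3, a $\kappa$-extension is admissible exactly when its class comes from a level on $G$. That level is unique, and it vanishes on $F$ by (2.3).

*Step 3: existence.* Suppose $\iota^*k=0$. The pullback of $k$ to $\mathfrak t$ lies in $\wedge^3\mathfrak t^*$. It is invariant under $-1$, because $k|_T$ is, so it vanishes. By (2.2) and (2.3), $k|_Q=\delta(\hat N)$ for some $\hat N$.

The cocycle $e(a(x,y))$ of an invariant alternating form $a$ changes $b$ by $\pm2a$ and does not change $\delta(\hat N)$. We can therefore make $b$ symmetric. Then $b=\kappa/2$.

*Step 4: uniqueness.* By (2.2) and (2.3), two extensions with the same class and the same $b$ differ by the image of a class in $H^2(F,\mathbb T)$. Lemma 2.1(b) kills that class. ∎

**Example.** Let $G$ be the normalizer of $T=\mathbb R/\mathbb Z$ in $SU(2)$, and let $\kappa(x,y)=2rxy$. Take $F=\langle s\rangle\cong\mathbb Z/4$ with $s\notin T$. Then $N$ is infinite cyclic, generated by $n=(1/2,s^2)$. Since $s(\hat n)\in\mathbb T\hat n^{-1}$, the element $s^2$ fixes $\hat n$. So (2.1) requires $4\mid r$, which is exactly when $rc_2$ vanishes on $F$. The other levels need a larger $F$.

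## 3. Algebras in crossed categories

An *$F$-crossed extension* is an $F$-crossed braided fusion category $\mathcal C=\bigoplus_{f\in F}\mathcal C_f$ with every $\mathcal C_f\ne0$ and with $\mathcal C_1$ nondegenerate. Its crossed braiding is $c:X\otimes Y\to f(Y)\otimes X$ for $X\in\mathcal C_f$. The braiding of the equivariantization $\mathcal C^F$ is $c$ followed by the equivariant structure of $Y$.

We use the following standard facts. Dimensions are Frobenius–Perron dimensions.

**(C1)** Let $A$ be a connected étale algebra in a nondegenerate braided fusion category $\mathcal D$. Its local modules form a nondegenerate category $\mathcal D_A^0$ of dimension $\dim\mathcal D/(\dim A)^2$. A braided tensor functor from $\mathcal D$ to a braided fusion category is fully faithful [DMNO, §3]. If $\mathcal D$ is unitary and $A$ is a Q-system, then $\mathcal D^0_A$ is unitary modular [BKL].

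**(C2)** If $A\subset B$ are connected étale algebras, then $B$ is a connected étale algebra in $\mathcal D_A^0$, and $(\mathcal D_A^0)_B^0\simeq\mathcal D_B^0$ [FFRS, §4].

**(C3)** The category $\mathcal C^F$ is nondegenerate, has dimension $|F|^2\dim\mathcal C_1$, and contains $\operatorname{Rep}F$ [DGNO, §4]. For $F'\subset F$, taking the fibre at the base coset gives
$$(\mathcal C^F)^0_{\operatorname{Fun}(F/F')}\simeq\Big(\bigoplus_{f\in F'}\mathcal C_f\Big)^{F'}.$$
Indeed, a module is an equivariant family of objects over $F/F'$. It is local exactly when each fibre is graded by the stabilizer of its point.

**Definition.** Let $\partial:M\to F$ be a crossed module of finite groups. An *$M$-algebra* is a commutative algebra $R=\bigoplus_{m\in M}R_m$ in $\mathcal C^F$ such that:

- the objects $R_m\in\mathcal C_{\partial m}$ are invertible and pairwise non-isomorphic;
- the structure maps consist of isomorphisms $\mathbf1\cong R_1$, $R_m\otimes R_n\cong R_{mn}$ and $f(R_m)\cong R_{f\cdot m}$.

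Such an algebra is connected. It is separable, because the average of the inverses of the multiplication maps is an equivariant bimodule splitting. Put
$$\mathcal C/\!\!/R=(\mathcal C^F)^0_R.$$
By (C1) and (C3), this category is nondegenerate, and
$$\dim(\mathcal C/\!\!/R)=\frac{|\operatorname{coker}\partial|^2}{|\ker\partial|^2}\,\dim\mathcal C_1. \tag{3.1}$$

If $\mathcal C$ is unitary, we may assume that the structure isomorphisms are unitary. The norms of the multiplication maps form a 2-cocycle of $M$ with values in $\mathbb R_{>0}$, which rescaling removes. For each $f$, the norms of the equivariance maps then form a homomorphism $M\to\mathbb R_{>0}$, which is trivial. Thus $R$ is a Q-system and $\mathcal C/\!\!/R$ is unitary modular.

For a homomorphism of finite groups $\phi:F'\to F$, let $\phi^*\mathcal C$ be the $F'$-crossed extension with components $\mathcal C_{\phi(h)}$, $h\in F'$. Put $M'=M\times_FF'$. An $M$-algebra $R$ gives an $M'$-algebra $\phi^*R$, whose $(m,h)$-component is $R_m$ placed in degree $h$.

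**Lemma 3.1.** *If $F'\to\operatorname{coker}\partial$ is onto, then $\phi^*\mathcal C/\!\!/\phi^*R\simeq\mathcal C/\!\!/R$.*

*Proof.* Define $U:\mathcal C^F\to(\phi^*\mathcal C)^{F'}$ by $(UX)_h=X_{\phi(h)}$. The inclusions
$$X_{\phi(g)}\otimes Y_{\phi(h)}\subset(X\otimes Y)_{\phi(gh)}$$
make $U$ lax monoidal. They commute with the braidings, which are given by the same maps on each summand. Since $UR=\phi^*R$, the functor $U$ induces a braided lax monoidal functor on local modules.

We show that this induced functor is monoidal. Let $A=\bigoplus_{m\in\ker\partial}R_m$, and let $\Sigma\subset F'$ map bijectively to $\operatorname{coker}\partial$. For an $R$-module $X$, each action map $X_f\otimes R_m\to X_{f\,\partial m}$ is invertible. Hence $X=\bigoplus_{s\in\Sigma}X_{\phi(s)}\otimes_AR$, and likewise for $UX$. Both $(UX\otimes_{UR}UY)_h$ and $U(X\otimes_RY)_h$ are therefore identified with
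$$\bigoplus_{s\in\Sigma}X_{\phi(s)}\otimes_AY_{\phi(s^{-1}h)},$$
and the comparison map becomes the identity.

The functor is fully faithful by (C1). The two crossed modules have the same kernel and cokernel, so it is an equivalence by (3.1). ∎

## 4. Twisted sectors of loop group nets

### Results used

We regard nets on the line $\mathbb R=S^1\setminus\{\infty\}$.

**(N1)** [Xu, Mü] Let a finite group $F$ act faithfully, by $\beta$, on a completely rational net $\mathcal A$. There is a strict unitary $F$-crossed extension $\mathcal C_F(\mathcal A)$ of $\operatorname{Rep}\mathcal A$, described as follows.

- Objects of degree $f$ are transportable finite-index endomorphisms of $\bigcup_I\mathcal A(I)$ that equal the identity to the left of some interval and $\beta_f$ to its right.
- The tensor product is composition. For intertwiners $s:\rho\to\rho'$ and $t$, we have $s\otimes t=s\rho(t)$.
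- The action is $f(\rho)=\beta_f\rho\beta_f^{-1}$ and $f(s)=\beta_f(s)$.
- The braiding $c_{\rho,\sigma}$ is $1$ when $\rho$ is localized to the left of $\sigma$.

The net $\mathcal A^F$ is completely rational, and $\mathcal C_F(\mathcal A)^F\simeq\operatorname{Rep}\mathcal A^F$. Equivariant objects can be represented by invariant endomorphisms, and the equivalence restricts these and their invariant intertwiners to $\mathcal A^F$.

For a non-faithful action we define $\mathcal C_F(\mathcal A)$ by pullback from the image of $F$. For the trivial net we take $\mathrm{Vec}_F$.

**(N2)** Let $\kappa$ be a positive level on $K=S\times\mathfrak z/L$. The net $\mathcal A=\mathcal A_{K,\kappa}=\mathcal A_S\otimes\mathcal A_L$ is the product of the loop group net and the lattice net [DX]. The algebra $\mathcal A(I)$ is generated by the operators $\pi(\gamma)$, where $\pi$ is the projective vacuum representation and $\gamma$ is a loop in $K$ supported in $I$. This net is completely rational, and its representation category is that of the corresponding vertex algebra [Gui].

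Let $a,b:\mathbb R\to\mathfrak t$ be smooth. Suppose $a$ has compact support, while $b$ is $0$ far to the left and a constant in $\Lambda$ far to the right. Then [PS, Ch. 4]
$$\pi(\exp a)\,\pi(\exp b)\,\pi(\exp a)^*=e\Big(\int\kappa(a,b')\Big)\pi(\exp b). \tag{4.1}$$
We orient the line so that the sign is as written.

For any smooth $a:\mathbb R\to\mathfrak t$, define an automorphism $\tau_a$ by
$$\tau_a|_{\mathcal A(I)}=\operatorname{Ad}\pi(\exp a_I),$$
where $a_I$ has compact support and equals $a$ near $\bar I$. Locality makes this well defined, and $\tau_a\tau_{\tilde a}=\tau_{a+\tilde a}$. Fix a smooth function $\theta$ that is $0$ far to the left and $1$ far to the right. For $x\in\mathfrak t$ put $\rho_x=\tau_{\theta x}$. We write $\tau_x$ for the automorphism given by the constant function $x$.

**(N3)** For $x\in\Lambda_w\oplus L^*$ we have $\tau_x=1$, and $\rho_x$ is the usual simple current, obtained from the vacuum by spectral flow. It is trivial exactly when $x\in\Lambda$ [Li, DX]. These are all the invertible sectors unless $S$ has a factor $E_8$ at level 2 [Fu].

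**(N4)** The group $O_S$ of diagram automorphisms preserving $\kappa$ acts on $\mathcal A_S$. The usual extension
$$1\to\mathfrak z/L^*\to\hat O_L\to O(L)\to1$$
acts on $\mathcal A_L$, with $y\in\mathfrak z$ acting as $\tau_y$ [DX, CKLW]. We call the elements of $O_S\times\hat O_L$ *standard automorphisms*. A standard automorphism covering the automorphism $\sigma$ of $K$ sends $\pi(\gamma)$ into $\mathbb T\pi(\sigma\circ\gamma)$. It therefore conjugates $\tau_a$ to $\tau_{\sigma a}$.

### Two computations

For $l\in\Lambda$, the space $\operatorname{Hom}(\rho_l,\mathbf1)$ is spanned by $w_l=\pi(\exp(-\theta l))$. Since $\int\theta\theta'=1/2$, formula (4.1) gives
$$\tau_x(w_l)=e(-\kappa(x,l))\,w_l,\qquad \rho_x(w_l)=e(-\kappa(x,l)/2)\,w_l. \tag{4.2}$$
Let $\hat\Lambda$ be the group of pairs $(l,w)$, with $w\in\operatorname{Hom}(\rho_l,\mathbf1)$ unitary, under the tensor product. Standard automorphisms act on it.

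**Lemma 4.1.**

(a) *$\hat\Lambda$ is a central extension of $\Lambda$ with commutator $(-1)^{\kappa(l,l')}$.*

(b) *An element of $O_S$ fixing $\alpha$ fixes the fibre over $\alpha^\vee$ pointwise.*

(c) *$\hat O_L$ maps isomorphically onto the group of automorphisms of $\hat\Lambda|_L$ that fix $\mathbb T$ and cover isometries of $L$.*

*Proof.* (a) By (4.2), $w_l\otimes w_{l'}=e(-\kappa(l,l')/2)\,w_lw_{l'}$. Also $w_{l'}\otimes w_l=w_{l'}\rho_{l'}(w_l)=w_lw_{l'}$.

(b) The automorphism fixes the root subgroup $SU(2)$ pointwise. So it multiplies $\pi(\gamma)$, for $\gamma\in LSU(2)$, by a character. That character is trivial because $LSU(2)$ is perfect [PS, §3.4]. The loop $\exp(-\theta\alpha^\vee)$ lies in this subgroup.

(c) The group $\hat O_L$ covers all of $O(L)$. By (4.2), its subgroup $\mathfrak z/L^*$ maps isomorphically onto $\operatorname{Hom}(L,\mathbb T)$, which is the group of automorphisms covering the identity. ∎

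Now let $F$ be a presentation of $G$. An action $\beta$ of $F$ by standard automorphisms is *compatible* if it covers the action of $F$ on $K$ and
$$\beta_{f_n}=\tau_{x_n}\quad\text{for all }n\in N.$$
In that case $\rho_n:=\rho_{x_n}$ is an invertible object of $\mathcal C_F(\mathcal A)$ of degree $f_n$. It is transportable, because changing $\theta$ changes it by an inner automorphism. We have equalities
$$\rho_m\otimes\rho_n=\rho_{mn},\qquad f(\rho_n)=\rho_{fnf^{-1}}.$$
By (N3), $\rho_m\cong\rho_n$ exactly when $m$ and $n$ agree in $M$. These are the twisted sectors of Theorem B.

**Lemma 4.2.** *The braiding $c_{\rho_m,\rho_n}$ is the scalar $e(\kappa(x_m,x_n)/2)$.*

*Proof.* Choose a step function $\theta_1$ whose step lies to the right of that of $\theta$. The unitary $v=\pi(\exp((\theta_1-\theta)x_n))$ transports $\rho_n$ to the right of $\rho_m$. Naturality of the braiding gives
$$c_{\rho_m,\rho_n}=\beta_{f_m}(v)^*\rho_m(v).$$
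Now apply (4.1). Since $\int(\theta_1-\theta)'=0$, we have $\beta_{f_m}(v)=\tau_{x_m}(v)=v$. Since $\int\theta(\theta_1-\theta)'=1/2$, we have $\rho_m(v)=e(\kappa(x_m,x_n)/2)\,v$. ∎

In particular, the self-braiding of a simple current is $e(h)$, where $h$ is its conformal weight. So our orientation gives the usual braiding.

## 5. The construction

Let $k$ be a positive level. Choose a presentation with $\iota^*k=0$, and an admissible $\kappa$-extension $\hat N$ representing $k$.

### The action on the net

By (2.1) and Lemma 4.1(a), the extensions $\hat N|_\Lambda$ and $\hat\Lambda$ have the same commutator. An isomorphism
$$j:\hat N|_\Lambda\to\hat\Lambda$$
can therefore be prescribed freely on lifts of a basis of $\Lambda$.

Choose $j$ arbitrarily over $L$. By Lemma 4.1(c), there is a unique standard action of $F$ on $\mathcal A_L$ that makes $j|_L$ equivariant. Let $F$ act on $\mathcal A_S$ through $O_S$. By admissibility and Lemma 4.1(b), the simple coroots have lifts permuted by $F$ in both extensions. Let $j$ match these lifts.

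We now have an action $\beta$ on $\mathcal A$ and an equivariant isomorphism $j$.

This action is compatible. Applying (2.1) to the pairs $(m,l)$ and $(l,m)$, with $l\in L$, gives
$$f_m(\hat l)=e(-\kappa(x_m,l))\,\hat l. \tag{5.1}$$
By (4.2) and Lemma 4.1(c), $\beta_{f_m}=\tau_{x_m}$ on $\mathcal A_L$. Both automorphisms are trivial on $\mathcal A_S$.

### The algebra

Put $\mathcal C=\mathcal C_F(\mathcal A)$. Let $\ell_n$ be the complex line associated with the fibre of $\hat N$ over $n$. Allowing infinite direct sums for the moment, form
$$R^\infty=\bigoplus_{n\in N}\ell_n\otimes\rho_n.$$
The multiplication and $F$-action of $\hat N$ make this an equivariant associative algebra. By Lemma 4.2, braiding followed by multiplication sends $\hat m\otimes\hat n$ to
$$e(\kappa(x_m,x_n)/2)\,f_m(\hat n)\,\hat m.$$
This equals $\hat m\hat n$ by (2.1). So $R^\infty$ is commutative.

Let $R^\infty_\Lambda$ be the subalgebra indexed by $\Lambda$. The map $j$ defines an equivariant algebra homomorphism $\varepsilon:R^\infty_\Lambda\to\mathbf1$. By commutativity, the left ideal generated by $\ker\varepsilon$ is two-sided. Let
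$$R=R^\infty\otimes_{R^\infty_\Lambda}\mathbf1$$
be the quotient algebra.

As a right $R^\infty_\Lambda$-module, $R^\infty$ is free on the summands indexed by coset representatives of $N/\Lambda$. Hence $R\cong\bigoplus_{n\in N/\Lambda}\rho_n$, and $R$ is an $M$-algebra.

**Definition.** $\mathrm{CS}(G,k)=\mathcal C/\!\!/R$.

By §3 this is a unitary modular category.

### Independence of the choices

Braided equivalences of unitary modular categories preserve the canonical ribbon structures, so it suffices to find braided equivalences.

*The isomorphism $j$.* Two choices differ by a character $\chi$ of $\Lambda$. On $L$, write $\chi=e(-\kappa(y,\cdot))$ with $y\in\mathfrak z$. Conjugation by $\tau_y$ fixes each $\rho_n$. By (4.2), it carries the first pair $(\beta,j|_L)$ to the second. We may therefore assume that the actions agree and that $\chi|_L=1$.

Then $\chi$ is $F$-invariant. The simple coroots form a basis of $\Lambda_r$ permuted by $F$. So $\chi=e(\xi)$ for an invariant linear form $\xi$ on $\mathfrak t$ vanishing on $\mathfrak z$. The equivariant automorphism $\hat n\mapsto e(\xi(x_n))\hat n$ carries one choice to the other.

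*Changing $F$ along a map.* Suppose $\phi:F'\to F$ is such that $\iota\phi$ is again a presentation. Then $N'=N\times_FF'$. The pulled-back data give $\phi^*\mathcal C$ and $\phi^*R$. By Lemma 3.1, the result is unchanged.

*The extension $\hat N$.* By Proposition 2.2, two choices become isomorphic after such a pullback.

*The pinning and the presentation.* Inner automorphisms preserve $k$, so we may conjugate a whole set of choices. We may thus assume that two presentations $F_1,F_2$ use the same pinning. By Lemma 2.1(a), we may also assume that their images generate a finite group $F_3\subset P$.

Choose a surjection $F_4\to F_3$ of finite groups that kills $k|_{F_3}$. The maps of presentations
$$F_1\leftarrow F_1\times_{F_3}F_4\to F_4\leftarrow F_2\times_{F_3}F_4\to F_2$$
show that $F_1$ and $F_2$ give equivalent categories.

Finally, an isomorphism of pairs $(G,k)$ transports all the choices. This proves the first assertions of Theorem A.

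## 6. Proof of the properties

**Part 1.** Take $F=1$. Then $M=\Pi/\Lambda=\ker(K\to G)$, and $R$ is the sum of the corresponding simple currents. Its local modules form the de-equivariantization of the centralizer of these currents. For simple $G$, use the standard identification of the affine and quantum group categories. The centralizer is Sawin's closed subset $\Gamma_Z$ with $Z=M$, and the de-equivariantization is his modular quotient.

**Part 2.** Here $\mathcal C=\mathrm{Vec}_F$ and $\mathcal C^F=Z(\mathrm{Vec}_F)$. The algebra $R$ is the twisted group algebra of $N=\ker(F\to G)$. By Schauenburg's theorem [DMNO, Thm 3.20], its local modules form the centre of the fusion category of $R$-modules in $\mathrm{Vec}_F$.

The simple objects of that fusion category are the free modules $\delta_f\otimes R$. The morphism spaces between them are the lines $\ell_n$. So it is the linearization of the 2-group defined by the crossed module $\hat N\to F$, whose class is $k$. This is $\mathrm{Vec}_G^k$, with the sign convention of §2.

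**Part 3.** For $G=K\rtimes F$ with its obvious presentation, $N=\Lambda$. By Lemma 4.1, $\hat\Lambda$ is an admissible $\kappa$-extension, so it defines a level. Taking $j=\mathrm{id}$ gives the original action and $R=\mathbf1$. Apply (N1).

**Part 4.** Use product data. The tensor product of endomorphisms gives a fully faithful crossed braided functor
$$\mathcal C_{F_1}(\mathcal A_1)\boxtimes\mathcal C_{F_2}(\mathcal A_2)\to\mathcal C_{F_1\times F_2}(\mathcal A_1\otimes\mathcal A_2). \tag{6.1}$$
It is an equivalence because the dimensions agree. It sends $R_1\boxtimes R_2$ to $R$.

**Part 5.** All degrees occurring in $R$ lie in $\ker(F\to\Gamma)$, so $\operatorname{Rep}\Gamma\subset\mathcal C^F$ centralizes $R$. Thus $V\mapsto V\otimes R$ is a braided functor $\operatorname{Rep}\Gamma\to\mathrm{CS}(G,k)$. It is fully faithful because $R_1$ is the only summand of $R$ isomorphic to $\mathbf1$.

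Put $F_H=\iota^{-1}(H)$ and $B=\operatorname{Fun}(F/F_H)=\operatorname{Fun}(G/H)$. Restricting our data to $F_H$ gives data for $(H,k|_H)$, with the same $N$ and $R$.

By (C2), we can condense $B\otimes R$ in either order. Condensing $R$ first gives the condensation of $B$ in $\mathrm{CS}(G,k)$. Condensing $B$ first gives $\mathrm{CS}(H,k|_H)$, by (C3). For $H=G_0$, this says that $\mathrm{CS}(G,k)$ is the equivariantization of a $\Gamma$-crossed extension of $\mathrm{CS}(G_0,k|_{G_0})$ [DGNO, §4].

**Part 6.** Let $F$ permute $|F|$ copies of the $E_8$ lattice net by its regular action. This gives a crossed extension of $\mathrm{Vec}$, classified by an element of $H^3(F,\mathbb T)$ [ENO]. By (6.1), these classes add under tensor products with the diagonal action. The $|F|$-th tensor power is therefore a net $\mathcal H$ with a faithful action and $\mathcal C_F(\mathcal H)\simeq\mathrm{Vec}_F$.

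It follows that $\mathcal C_F(\mathcal A\otimes\mathcal H)\simeq\mathcal C$, and so $\mathcal C^F\simeq\operatorname{Rep}((\mathcal A\otimes\mathcal H)^F)$. The commutative Q-system $R$ defines a finite-index local extension of this orbifold. That extension is completely rational, and its representations are the local $R$-modules [BKL].

**Part 7.** Choose a presentation $F$ of $G'$ that kills $p^*k$. It also presents $G$. Use primes for the data of $G'$. Then $L'\subset L$ and $N'\subset N$. Since $\ker p$ centralizes $G'_0$, it lies in $Q'$, and so $N/N'\cong\ker p$. If $\hat N$ represents $k$, then $\hat N|_{N'}$ represents $p^*k$.

The net of $K'$ is the sublattice net $\mathcal A'=\mathcal A^D$, where $D=L'^*/L^*$ acts by the automorphisms $\tau_y$. Use the restrictions of $\beta$ and $j$ on $\mathcal A'$. The equality $\beta_{f_n}=\tau_{x_n}$ holds there for every $n\in N$.

Applying the construction of §5 to $\mathcal A'$ and the whole of $\hat N$ gives an $N/\Lambda'$-algebra $R''\supset R'$. By (C2), this is a connected étale algebra of dimension $|\ker p|$ in $\mathrm{CS}(G',p^*k)$, and its condensation is $\mathcal C'/\!\!/R''$. It remains to show that $\mathcal C'/\!\!/R''\simeq\mathcal C/\!\!/R$. If $L'=L$, the two are equal.

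In general, put $\tilde F=D\rtimes F$ and $\mathcal B=\mathcal A\otimes\mathcal H$, with $\mathcal H$ as in Part 6 and $D$ acting trivially on $\mathcal H$. This makes the action of $\tilde F$ faithful without changing the crossed categories. By (N1),
$$\mathcal C_{\tilde F}(\mathcal B)^{\tilde F}\simeq\operatorname{Rep}\mathcal B^{\tilde F}\simeq\mathcal C_F(\mathcal B^D)^F\simeq(\mathcal C')^F.$$
The first two equivalences come from restriction. Their composite therefore restricts $D$-invariant endomorphisms and intertwiners to $\mathcal B^D$.

The $\rho_n$ commute with $D$. The structure maps of $R''$ are built from scalars and the $w_l$ with $l\in\Lambda'$, and these are $D$-invariant by (4.2). So the same formulas define an algebra $\tilde R$ in $\mathcal C_{\tilde F}(\mathcal B)^{\tilde F}$, which corresponds to $R''$.

The map $j$ identifies the subalgebra of $\tilde R$ indexed by $\Lambda/\Lambda'$ with the group algebra $\mathbb C[\Lambda/\Lambda']$. Here $F$ permutes the basis, and by (4.2) the group $D$ acts through its perfect pairing with $\Lambda/\Lambda'$. This subalgebra is thus $\operatorname{Fun}(\tilde F/F)$, and evaluation at the base coset is $\varepsilon$.

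By (C3), condensing it gives $\mathcal C^F$. It sends $\tilde R$ to its fibre at the base coset, which is $R$. Now (C2) gives $\mathcal C'/\!\!/R''\simeq\mathcal C/\!\!/R$. This completes the proof of Theorem A. ∎

## 7. The converse theorems

*Proof of Theorem B.* If $\kappa$ comes from a level on $G$, then §5 constructs the action and the algebra.

Conversely, suppose we have a compatible action and an $M$-algebra $R$ with $R_{[n]}\cong\rho_n$. By §3, we may assume that its structure isomorphisms are unitary. Let
$$\hat N=\{(n,v):\ n\in N,\ v:\rho_n\to R_{[n]}\text{ unitary}\}.$$
The multiplication of $R$ makes this a central extension of $N$. The equivariant structure gives an action of $F$. By Lemma 4.2, commutativity of $R$ is exactly (2.1).

Since $R_1=\mathbf1$, we have $\hat N|_\Lambda=\hat\Lambda$. So $\hat N$ is admissible by Lemma 4.1(b). Proposition 2.2 now gives a level $k$ with form $\kappa$.

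Run the construction of §5 with this $\hat N$ and with $j=\mathrm{id}$. By Lemma 4.1(c), it returns the given action. The evaluation maps $\ell_n\otimes\rho_n\to R_{[n]}$ identify the resulting algebra with $R$. Hence $\mathcal C/\!\!/R\simeq\mathrm{CS}(G,k)$. ∎

*Proof of Theorem C.* Pull back the group of standard automorphisms along $\Gamma\to O_S\times O(L)$. This gives an extension of $\Gamma$ by a torus. By Lemma 2.1(a), there is a surjection of finite groups $\phi:F\to\Gamma$ with a standard action $\beta$ of $F$ covering the given action on $K$.

The crossed extensions $\phi^*\mathcal E$ and $\mathcal C=\mathcal C_F(\mathcal A)$ induce the same classes of autoequivalences. By [ENO, Thms 1.1 and 7.12], crossed extensions are classified by maps from $BF$ to a space with three homotopy groups. These are the group of classes of braided autoequivalences, the finite group $\mathrm{Inv}$ of invertible objects, and $\mathbb C^\times$.

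Our two maps agree on $\pi_1$. The successive obstructions to a homotopy between them lie in $H^2(F,\mathrm{Inv})$ and $H^3(F,\mathbb C^\times)$. Applying Lemma 2.1(b) twice, we may enlarge $F$ so that $\phi^*\mathcal E\simeq\mathcal C$.

Put $F_0=\ker\phi$. Lemma 3.1, applied to the unit algebra of $\mathcal E$, gives an $F_0$-algebra $R$ in $\mathcal C$ with
$$\mathcal C/\!\!/R\simeq\mathcal E^\Gamma.$$

Let $f\in F_0$. It acts trivially on $K$, so $\beta_f=\tau_y$ for some $y\in\mathfrak z$. By (N3), $R_f$ is isomorphic to $\rho_x$, placed in degree $f$, for some $x\in y+(\Lambda_w\oplus L^*)$. This $x$ is unique modulo $\Lambda$, and $\tau_x=\beta_f$.

Put $z(f)=\exp x\in Z(K)$. The structure isomorphisms of $R$ show that $z:F_0\to Z(K)$ is an $F$-equivariant homomorphism. Hence $\{z(f)^{-1}f:f\in F_0\}$ is a normal subgroup of $K\rtimes F$ that meets $K$ trivially. Let $G$ be the quotient.

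Then $G_0=K$ and $\pi_0G=\Gamma$. The map $F\to G$ is a presentation with $M\cong F_0$, the action $\beta$ is compatible, and $R$ is an $M$-algebra on the sectors $\rho_n$. Theorem B gives a level $k$ with $\mathcal E^\Gamma\simeq\mathrm{CS}(G,k)$. ∎

## References

- [BCPT] J. Berean-Dutcher, C. Córdova, J. Parra-Martinez, R. Tuddenham, *The Anyon Atlas*, arXiv:2610.25439.
- [BKL] M. Bischoff, Y. Kawahigashi, R. Longo, *Characterization of 2D rational local conformal nets and its boundary conditions: the maximal case*, Doc. Math. 20 (2015).
- [BMT] D. Buchholz, G. Mack, I. Todorov, *The current algebra on the circle as a germ of local field theories*, Nucl. Phys. B Proc. Suppl. 5 (1988).
- [CKLW] S. Carpi, Y. Kawahigashi, R. Longo, M. Weiner, *From vertex operator algebras to conformal nets and back*, Mem. AMS 254 (2018).
- [DGNO] V. Drinfeld, S. Gelaki, D. Nikshych, V. Ostrik, *On braided fusion categories I*, Selecta Math. 16 (2010).
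- [DMNO] A. Davydov, M. Müger, D. Nikshych, V. Ostrik, *The Witt group of non-degenerate braided fusion categories*, J. reine angew. Math. 677 (2013).
- [DW] R. Dijkgraaf, E. Witten, *Topological gauge theories and group cohomology*, Comm. Math. Phys. 129 (1990).
- [DX] C. Dong, F. Xu, *Conformal nets associated with lattices and their orbifolds*, Adv. Math. 206 (2006).
- [EG] D. Evans, T. Gannon, *Reconstruction and local extensions for twisted group doubles, and permutation orbifolds*, Trans. AMS 375 (2022).
- [ENO] P. Etingof, D. Nikshych, V. Ostrik, *Fusion categories and homotopy theory*, Quantum Topol. 1 (2010).
- [FFRS] J. Fröhlich, J. Fuchs, I. Runkel, C. Schweigert, *Correspondences of ribbon categories*, Adv. Math. 199 (2006).
- [FHT] D. Freed, M. Hopkins, C. Teleman, *Loop groups and twisted K-theory III*, Ann. of Math. 174 (2011).
- [FQ] D. Freed, F. Quinn, *Chern–Simons theory with finite gauge group*, Comm. Math. Phys. 156 (1993).
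- [Fu] J. Fuchs, *Simple WZW currents*, Comm. Math. Phys. 136 (1991).
- [Gal] D. Galviz, *Equivalence of toral Chern–Simons and Reshetikhin–Turaev theories*, arXiv:2604.01982.
- [Gan] N. Ganter, *Categorical tori*, arXiv:1406.7046.
- [Gui] B. Gui, *Unbounded field operators in categorical extensions of conformal nets*, arXiv:2010.03095.
- [He] A. Henriques, *The classification of chiral WZW models by $H^4_+(BG,\mathbb Z)$*, arXiv:1602.02968.
- [KT] Y. Katayama, M. Takesaki, *Outer actions of a countable discrete amenable group on approximately finite dimensional factors I*, arXiv:math/0301375.
- [Li] H. Li, *Certain extensions of vertex operator algebras of affine type*, Comm. Math. Phys. 217 (2001).
- [MS] G. Moore, N. Seiberg, *Taming the conformal zoo*, Phys. Lett. B 220 (1989).
- [Mü] M. Müger, *Conformal orbifold theories and braided crossed G-categories*, Comm. Math. Phys. 260 (2005).
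- [PS] A. Pressley, G. Segal, *Loop Groups*, Oxford University Press, 1986.
- [Sa] S. Sawin, *Jones–Witten invariants for nonsimply connected Lie groups and the geometry of the Weyl alcove*, Adv. Math. 165 (2002).
- [Sc] A. Schopieray, *Prime decomposition of modular tensor categories of local modules of Type D*, arXiv:1810.09057.
- [Wi] D. Wigner, *Algebraic cohomology of topological groups*, Trans. AMS 178 (1973).
- [Xu] F. Xu, *Algebraic orbifold conformal field theories*, Proc. Natl. Acad. Sci. USA 97 (2000).
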